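\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{A rational model for configuration spaces of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a graphical model over $\Q$ for the configuration spaces of any closed oriented topological manifold of dimension at least three. We deduce the Lambrechts--Stanley conjecture over $\Q$. In particular, the rational homotopy type of a simply connected closed manifold determines that of its configuration spaces.

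For this it suffices that the first Betti number vanishes. We show that this condition cannot be dropped in any dimension at least three.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected oriented manifold of dimension $D$, and let
\[
\Conf_n(M)=\{(x_1,\dots,x_n)\in M^n\mid x_i\ne x_j\text{ for }i\neq j\}.
\]
F\'elix, Halperin and Thomas ask whether, for simply connected $M$, the rational homotopy type of $M$ determines that of $\Conf_n(M)$ \cite[Problem 8, p.~518]{FHT}. For smooth complex projective varieties this follows from the work of Fulton--MacPherson \cite{FM} and Kriz \cite{Kr}, see also Totaro \cite{To}. Lambrechts and Stanley \cite{LS3} attached an explicit differential graded commutative algebra (dgca) $F(A,n)$ to any Poincar\'e duality model $A$ of $M$, and conjectured that it is a rational model of $\Conf_n(M)$. For $n=2$ this is known if $M$ is $2$-connected \cite{LS1}, or simply connected of even dimension \cite{CB}.

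Campos and Willwacher \cite{CW} built a graphical model over $\R$ for the configuration spaces of smooth $M$, and proved real homotopy invariance in the simply connected case. Idrissi \cite{I1} proved the real form of the Lambrechts--Stanley conjecture for smooth $M$. Both papers rely on configuration space integrals, which require real coefficients and a smooth structure. Willwacher \cite{W2} later obtained rational models by obstruction theory, for smooth parallelized manifolds. Integrally, Idrissi \cite{I2} recently proved homotopy invariance of $\Conf_n(M)$ for smooth $n$-connected $M$, $n\geq2$.

In this paper we solve the rational problem in full. The manifold need not be parallelizable, smooth or triangulable.

\subsection*{Outline and statement of the main results}
Fix a quasi-isomorphism of rational dgcas $\sigma\colon R\to A_{PL}(M)$, and a cocycle $\Delta\in R\otimes R$ which represents the diagonal class and satisfies $\Delta_{21}=(-1)^D\Delta_{12}$. Following \cite{Ko,CW,I1} one considers graphs with $n$ external vertices and any number of internal vertices, all decorated by $R$. The differential contracts edges and cuts them into $\Delta$. A \emph{partition function} $Z$ turns components without external vertices into numbers, compatibly with the differential. The result is a dgca $\Graphs_R^Z(n)$, see Section~\ref{sec:graphs}.

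\begin{thm}\label{thm:main}
Let $M$ be a closed connected oriented topological manifold of dimension $D\ge3$. For any $(R,\sigma,\Delta)$ as above there is a $\Q$-valued partition function $Z$ and a zigzag of quasi-isomorphisms of dgcas over $\Q$
\[
\Graphs_R^Z(n)\simeq A_{PL}(\Conf_n(M)),
\]
compatible with permuting and forgetting points.
\end{thm}

\begin{thm}\label{thm:LS}
Suppose in addition that $D\geq4$ and $H^1(M;\Q)=0$. For every rational Poincar\'e duality model $A$ of $M$ there is a zigzag of quasi-isomorphisms of dgcas over $\Q$
\[
F(A,n)\simeq A_{PL}(\Conf_n(M)),
\]
compatible with permuting and forgetting points.
\end{thm}

This proves the Lambrechts--Stanley conjecture. In lower dimensions the conjecture only concerns $S^2$ and $S^3$, which are treated directly in \cite{Kr,I1}.

\begin{cor}\label{cor:inv}
Let $M,M'$ be closed connected oriented topological manifolds with vanishing first Betti number. If $A_{PL}(M)\simeq A_{PL}(M')$, then $A_{PL}(\Conf_n(M))\simeq A_{PL}(\Conf_n(M'))$ for all $n$. In particular, the rational homotopy type of a simply connected closed topological manifold determines that of all its configuration spaces.
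\end{cor}

Campos and Willwacher suggest that the loop terms of the partition function reflect a failure of invariance when $H^1(M)\neq0$. We show that invariance does fail, already for two points and over $\R$.

\begin{thm}\label{thm:counter}
For every $D\geq3$ there is a closed oriented smooth $D$-manifold $M$ with $A_{PL}(M)\simeq A_{PL}(S^1\times S^{D-1})$ such that the de Rham algebras of $\Conf_2(M)$ and $\Conf_2(S^1\times S^{D-1})$ are not quasi-isomorphic.
\end{thm}

This differs from the example of Longoni and Salvatore \cite{LoS}, where configuration spaces of lens spaces are distinguished through their universal covers.

The proof of Theorem~\ref{thm:main} uses no fiber integrals. We represent the Thom class of the diagonal by a section of a flabby sheaf, supported on the diagonal itself. This lets us map decorated graphs to \emph{local graphs}, whose coefficients are germs along diagonals. Defining all graph integrals at once then amounts to finding an augmentation of one dgca. The obstructions vanish for degree reasons, except at loop order one. There we show that they are unchanged both by surgery and by reversing the orientation, and hence vanish too.

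The use of local graphs is inspired by Epstein--Glaser renormalization \cite{EG} and by the chiral homology of the unit in \cite{BD}. The surgery argument is in the spirit of cut-and-paste invariants \cite{KKNO}.

\begin{rem}
For parallelized smooth manifolds, the models of \cite{CW,I1,W2} also capture the action of the little disks operad. We make no claim about this action, nor about integral homotopy invariance.
\end{rem}

\subsection*{Plan of the paper}
Section~\ref{sec:graphs} contains the combinatorics of graphs. In Section~\ref{sec:local} we introduce local graphs, and in Section~\ref{sec:partition} we construct the augmentation. Theorems~\ref{thm:main}, \ref{thm:LS} and \ref{thm:counter} are proved in Sections~\ref{sec:proof}, \ref{sec:LS} and \ref{sec:counter}. The last section is independent of the others.

\subsection*{Notations and conventions}
Until Section~\ref{sec:counter} the ground field is $\Q$. Dgcas are cohomologically $\mathbb Z$-graded and carry the model structure of \cite{Hi}. For cohomologically connected non-negatively graded dgcas this gives the usual notion of quasi-isomorphism type \cite[Section 1.1]{I1}. We always choose cofibrations to be cell attachments, so that base change along them is exact and preserves quasi-isomorphisms.

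We label points by finite sets $S$ and write $\Conf_S=\Conf_S(M)$. A \emph{collection} is a functor from finite sets and injections to dgcas. An expression $x_{12}$ is \emph{symmetric} if $x_{21}=(-1)^Dx_{12}$. The diagonal class is the unique class $[\Delta]\in H^D(M\times M)$ with
\begin{equation}\label{eq:diag}
[\Delta](a\otimes1)=[\Delta](1\otimes a)\ \text{ for all }a,\qquad ({\textstyle\int}\otimes\id)[\Delta]=1,
\end{equation}
where $\int$ is evaluation on the fundamental class. The \emph{loop order} of a graph is its first Betti number. Pairs of natural numbers are ordered lexicographically. Our filtrations on complexes of graphs are increasing, exhaustive and well-ordered, so quasi-isomorphisms can be detected on the associated graded.

\section{Graph complexes}\label{sec:graphs}

\subsection{Graphs with coefficients}
We use the tadpole-free version of the twisting construction of \cite{CW,I1}. Let $C$ be a functor from finite sets and all maps to dgcas, and let $\tau\in C(\{1,2\})$ be a symmetric cocycle of degree $D$. Put
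\[
\Tw_C(S)=\bigoplus_{k\ge0}\Bigl(o_1\cdots o_k\cdot C(S\sqcup\{1,\dots,k\})[s_{ij}]\Bigr)_{\Sigma_k}.
\]
Here the $o_i$ have degree $-D$, the $s_{ij}=(-1)^Ds_{ji}$ have degree $D-1$ and are indexed by distinct $i,j\in S\sqcup\{1,\dots,k\}$, and all symbols commute in the graded sense. A monomial is a graph with edges $s_{ij}$, \emph{external} vertices $S$ and $k$ \emph{internal} vertices. The product glues graphs along $S$.

The differential is $\delta=d-c$. The derivation $d$ extends the differential of $C$ by $do_i=0$ and $ds_{ij}=\tau_{ij}$; we say that it \emph{cuts} edges. The operator $c$ \emph{contracts} edges. It is the sum, over unordered pairs $\{i,j\}$ with at least one internal vertex $i$, of
\[
c_{ij}=\mu_{ij}\circ\frac{\partial}{\partial s_{ji}}\circ\frac{\partial}{\partial o_i},
\]
where $\mu_{ij}$ replaces $i$ by $j$ and sets $s_{jj}=0$. If $j$ is internal too, then $c_{ij}=c_{ji}$ on coinvariants.

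If $D$ is odd, then $\tau_{jj}=0$ and $\mu_{ij}$ is a chain map. If $D$ is even, then $s_{ij}^2=0$, so $\mu_{ij}$ is only applied to expressions without $s_{ij}$, and on those it is a chain map. In both cases $c$ anticommutes with $d$. Also $c^2=0$, because the two orders of contracting two edges give opposite signs. Thus $\Tw_C$ is a collection. The same case distinction shows that for symmetric $\eta$ of degree $D-1$ the substitution
\begin{equation}\label{eq:subst}
s_{ij}\mapsto s_{ij}+\eta_{ij}
\end{equation}
commutes with $c$. It is therefore an isomorphism from the collection defined by $\tau+d\eta$ to the one defined by $\tau$.

\subsection{Partition functions}
Let $R$ be a dgca with $H(R)=H^\bullet(M)$, and let $\Delta\in R\otimes R$ be a symmetric cocycle representing the diagonal class. We write $\Tw_R$ for the collection given by $C(V)=R^{\otimes V}$ and $\tau=\Delta$. The algebra $\Tw_R(\emptyset)$ is free on the connected graphs. Filtering by numbers of edges shows that it is cofibrant, and that $\Tw_R(S)$ is a semi-free module over it.

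\begin{defi}
A \emph{partition function} is a dgca map $Z\colon\Tw_R(\emptyset)\to\Q$ whose value on a single vertex decorated by a cocycle $r$ is $Z(o\,r)=\int[r]$. We set
\[
\Graphs_R^Z(S)=\Tw_R(S)\otimes_{\Tw_R(\emptyset)}\Q.
\]
\end{defi}

This algebra is spanned by the graphs in which every component has an external vertex. Homotopic partition functions give quasi-isomorphic collections, by base change along a homotopy $\Tw_R(\emptyset)\to\Q[t,dt]$.

A \emph{leaf} is a univalent internal vertex. Decorations never count towards the valence. For a leaf $i$ attached to $j$ and decorated by a cocycle $a$,
\begin{equation}\label{eq:leaf}
\delta(o_is_{ji}a_i)=o_i\Delta_{ij}a_i-a_j.
\end{equation}
By \eqref{eq:diag}, the two terms cancel in cohomology once $\int$ is applied at the vertex $i$. We therefore write $b$ for the part of $c$ that contracts only edges not ending at a leaf. These contractions neither create nor destroy leaves, and $b^2=0$.

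\subsection{The cohomology of the contraction differential}
Let $H$ be a non-negatively graded commutative algebra with $H^0=\Q$. Let $G_H(S)$ be spanned by the $H$-decorated graphs in which every component has an external vertex. Let $C_{g,e}(H)$ be spanned by the connected $H$-decorated graphs without external vertices, of loop order $g$ and with $e$ edges. The next two lemmas are versions of arguments in \cite[Chapter 8]{LV}, \cite[Proposition 3.4]{W1} and \cite{CW,I1}.

\begin{lemma}\label{lem:rooted}
The inclusion
\[
G_H(S)\otimes\Bigl(H\oplus\bigoplus_{j\in S}\Q s_{0j}\Bigr)\longrightarrow G_H(S\sqcup\{0\}),
\]
in which $H$ decorates the vertex $0$, is a quasi-isomorphism for $b$. In particular $H(G_\Q(\{0\}),b)=\Q$.
\end{lemma}

\begin{proof}
Put $K\Gamma=0$ if $0$ is isolated in $\Gamma$. Otherwise, obtain $K\Gamma$ by renaming $0$ as a new internal vertex $i$ and multiplying by $o_is_{0i}$ on the left. Note that $i$ is not a leaf. In $bK\Gamma$, contracting the new edge gives $\Gamma$. Contracting an edge from $i$ to $S$ gives a graph in the subcomplex. All other terms cancel against $Kb\Gamma$. Hence $\id-bK-Kb$ takes values in the subcomplex. It is the identity there. This is clear if $0$ is isolated, and for $\Gamma=s_{0j}\Gamma'$ the contractions of the two edges at $i$ cancel each other.
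\end{proof}

\begin{lemma}\label{lem:vacuum}
\begin{enumerate}
\item The graphs with a leaf span a direct summand of $(C_{g,\bullet}(H),b)$ which is exact at every $e\geq2$.
\item If $D\ge3$ and $g\geq2$, the cohomology of $(C_{g,\bullet}(\Q),b)$ lies in degrees $\geq0$.
\item If $D\geq4$ and $H^1=0$, then $(C_{g,\bullet}(H),b)$ has no cohomology of degree $0$ with $e\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number $\ell$ of leaves is preserved by $b$. If $e\ge 2$, no two leaves are adjacent. Let $K$ be the sum over the leaves of the operation that subdivides the edge at the leaf by an undecorated vertex. Exactly one of the two resulting edges is contracted by $b$, so $bK+Kb=\ell\cdot\id$.

(2), (3) It remains to consider leafless graphs with $g\geq1$. Call a vertex \emph{essential} unless it is bivalent and undecorated, and filter by the number of essential vertices. The graphs with no essential vertex are the undecorated cycles $L_k$ with $k$ vertices, which have loop order $1$ and degree $-k$.

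Any other graph arises from a core graph on its essential vertices by putting $r\geq0$ inessential vertices on each edge, with $r\geq1$ on tadpoles of the core. The $r+1$ contractions along such a string have alternating signs. On the associated graded, the string with $r$ vertices is thus sent to the one with $r-1$ vertices if $r\geq2$ is even, and to zero otherwise. So the strings with $r\geq1$ form an acyclic direct summand. Take the tensor product over the edges of the core, and then coinvariants under its symmetries. We find that only graphs all of whose vertices are essential survive.

The degree of such a graph with decorations $a_v$ is
\[
(D-3)(g-1)+\sum_v\bigl(\operatorname{val}(v)+|a_v|-3\bigr).
\]
In case (2) all valences are at least $3$, so the degree is non-negative. In case (3) every summand is non-negative, and bivalent vertices contribute at least $1$. If $g=1$ all vertices are bivalent, and if $g\ge2$ the first term is positive. So the degree is positive.
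\end{proof}

\subsection{Adding a point}
For a collection $X$ with natural dgca maps $R^{\otimes S}\to X(S)$, define the dg $X(S)$-module
\[
X^+(S)=X(S)\otimes\Bigl(R\oplus\bigoplus_{j\in S}\Q s_{0j}\Bigr),\qquad ds_{0j}=\Delta_{0j}\in X(S)\otimes R.
\]
A map of such collections that is a quasi-isomorphism on $X(S)$ is also one on $X^+(S)$.

\begin{prop}\label{prop:add}
For $X=\Graphs_R^Z$, the inclusion $X^+(S)\to X(S\sqcup\{0\})$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Filter both sides by $e-k\geq0$, the number of edges minus the number of internal vertices. This number is preserved by contractions and by cutting off a tree of internal vertices. All other cuts lower it. For fixed $e-k$, take the spectral sequence of the filtration by $e$. Its first page consists of graphs decorated by $H=H(R)$. The differential on this page contracts edges and cuts off leaves, so it is $-b$ by \eqref{eq:leaf}. Now apply Lemma~\ref{lem:rooted}.
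\end{proof}

\section{Local graphs}\label{sec:local}

\subsection{A flabby sheaf of forms}
For a topological manifold $X$, let $\Omega(X)$ be the quotient of $A_{PL}(X)$ by the forms that vanish on all members of some open cover. It is contravariant for all continuous maps.

Polynomial forms extend from simplicial subsets \cite[\S10]{FHT}. Hence $\Omega(X)$ is the colimit, over open covers, of the forms on the simplicial set of small singular simplices, and $A_{PL}(X)\to\Omega(X)$ is a quasi-isomorphism. As for singular cochains \cite[I.6--I.7]{Br}, paracompactness implies that $\Omega$ is a sheaf on $X$. It is flabby by the extension property, and it resolves the constant sheaf $\Q$.

We use two standard consequences \cite[Chapter II]{Br}.
\begin{itemize}
\item The sections supported in a closed set $Y$ compute $H^\bullet(X,X\setminus Y)$.
\item If $Y\subset X$ is a locally closed submanifold, the \emph{germs along $Y$} form the quotient of $\Omega(X)$ by the sections vanishing near $Y$. Restriction of germs to $\Omega(Y)$ is a quasi-isomorphism. The same holds with compact supports in $Y$.
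\end{itemize}
In particular, the Thom class in $H^D(M\times M,\Conf_2(M))$ is represented by a cocycle $\tau\in\Omega(M\times M)$ \emph{supported on the diagonal}. We choose its sign so that it represents $[\Delta]$. The flip multiplies the Thom class by $(-1)^D$, so by averaging we may take $\tau$ symmetric. Let $\Tw_\Omega$ be the collection defined by $C(V)=\Omega(M^V)$ and $\tau$.

\subsection{The algebra of local graphs}
For a graph $\gamma$ with external vertices $S$ and $k$ internal vertices, put
\[
M_\gamma=\{x\in\Conf_S\times M^k\mid x_i=x_j\text{ for every edge }ij\text{ of }\gamma\}.
\]

\begin{lemma}
The elements $\alpha\gamma$, with $\alpha\in\Omega(M^S\times M^k)$ vanishing near $M_\gamma$, span a dg ideal of $\Tw_\Omega(S)$ which is natural in $S$.
\end{lemma}

\begin{proof}
Products, contractions and injections of external vertices pull coefficients back along maps that respect the sets $M_\gamma$. Cutting an edge $ij$ gives $\pm\tau_{ij}\alpha\,(\gamma\setminus ij)$. Let $x\in M_{\gamma\setminus ij}$. If $x_i=x_j$, then $\alpha$ vanishes near $x$. If $x_i\neq x_j$, then $\tau_{ij}$ does.
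\end{proof}

We denote the quotient by $\Loc(S)$. In it the coefficient of $\gamma$ is a germ along $M_\gamma$. The graph without edges and internal vertices gives a map of collections $\Omega(\Conf_S)\to\Loc(S)$.

Choose a symmetric $h\in\Omega^{D-1}(M\times M)$ with $dh=(\sigma\otimes\sigma)\Delta-\tau$. Applying $\sigma$ to the decorations and substituting $s_{ij}\mapsto s_{ij}+h_{ij}$ as in \eqref{eq:subst} gives a map of collections
\begin{equation}\label{eq:toloc}
\Tw_R\longrightarrow\Loc.
\end{equation}
It sends an edge between external vertices $i,j$ to $h_{ij}\in\Omega(\Conf_S)$, because $M_\gamma$ is empty for $\gamma=s_{ij}$.

\section{The partition function}\label{sec:partition}

Write $\V=\Loc(\emptyset)$, and let $\V_g\subset\V$ be the subcomplex of graphs of loop order at most $g$. The goal of this section is the following result.

\begin{prop}\label{prop:z}
If $D\geq3$, there is a morphism $z\colon\V\to\Q$ in the homotopy category of dgcas with $z[o\,\alpha]=\int\alpha$ for all $\alpha\in H^\bullet(M)$.
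\end{prop}

\subsection{A free model}
Give a graph of loop order $g$ with $e$ edges the \emph{weight} $(g,e)$. Cuts and contractions lower the weight. The space $M_\gamma$ has one factor $M$ for each component of $\gamma$. Hence
\[
H(\gr\V)=\Sym(W),\qquad W=\bigoplus_{g\geq0}W_g,\qquad W_g=H^\bullet(M)\otimes C_{g,\bullet}(\Q).
\]
There is a dgca $B=(\Sym(W),\partial)$, with $\partial$ strictly lowering the weight, and a filtered map $f\colon B\to\V$ which induces this identification. It is built like the filtered models of \cite{HS}, by induction over the well-ordered set of weights.

Indeed, suppose that $\partial$ and $f$ are defined in weights $<\lambda$, so that $f$ is a quasi-isomorphism on the parts of weight $<\lambda$. Represent a basis element $w\in W$ of weight $\lambda$ by $\tilde w\in\V$. Then $\delta\tilde w$ is a cocycle of weight $<\lambda$. So $\delta\tilde w=f(x)+\delta y$ with $x,y$ of weight $<\lambda$ and $\partial x=0$. Put $\partial w=x$ and $f(w)=\tilde w-y$.

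The map $f$ is a quasi-isomorphism. We construct $z\colon B\to\Q$ by induction on the loop order of the generators.

\subsection{Trees}\label{sec:trees}
A tree with $k$ vertices and coefficient $\alpha\in H^\bullet(M)$ has degree $|\alpha|-D-(k-1)\leq0$. So the degree $0$ part of $W_0$ is $o\,H^D(M)$, and we define $z_0(o\,\alpha)=\int\alpha$. The degree $-1$ part consists of single vertices, which are closed, and of single edges with $\alpha\in H^D(M)$. On the latter, $z_0\partial$ gives $\pm(\int\alpha-\int\alpha)=0$ by \eqref{eq:leaf}. So $z_0$ is a dgca map on $B_0=\Sym(W_0)$.

We also write $z_0$ for the induced map $H^0(\V_0)\to\Q$. The degree count shows that the algebra $H^0(\V_0)$ is generated by the classes of single vertices.

\subsection{The obstructions}
Let $g\geq1$, and suppose $z$ is defined on the sub-dgca $B_{<g}$ generated by $W_0,\dots,W_{g-1}$. We have $\partial W_g\subset B_{<g}\oplus B_0W_g$. Applying $z$ to $B_{<g}$ and $B_0$ gives a complex $\Q\oplus W_g$, whose differential has components
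\[
\kappa_g\colon W_g\to\Q,\qquad\partial'\colon W_g\to W_g.
\]
An extension of $z$ is a functional $z_g$ of degree $0$ on $W_g$ with $z_g\partial'+\kappa_g=0$. It exists if and only if $\kappa_g$ vanishes on $H^{-1}(W_g,\partial')$.

Filter $W_g$ by the number of edges, which $\partial'$ lowers. Since $f$ identifies the spectral sequences of $B$ and $\V$, the part of $\partial$ from weight $(g,e)$ to weight $(g,e-1)$ is given by contracting an edge or cutting a separating edge. So the part of $\partial'$ that removes exactly one edge contracts edges and cuts off leaves. By \eqref{eq:leaf} it equals $-\id\otimes b$. Lemma~\ref{lem:vacuum}(2) now gives
\[
H^{-1}(W_g,\partial')=0\qquad\text{for }g\geq2.
\]
It remains to treat $g=1$.

\subsection{The one-loop obstruction}
In this subsection closed manifolds may be disconnected. For $U\subset M$ open, let $\V(U)\subset\V$ be the sub-dgca of germs with compact support in $U_\gamma\subset M_\gamma$. It depends only on $U$ and $\tau|_{U\times U}$. The degree count of Section~\ref{sec:trees} applies with $H_c^\bullet(U)$ in place of $H^\bullet(M)$. Thus $H^0(\V_0(U))$ is generated by single vertices, and the restriction of $z_0$ to it does not depend on the ambient manifold.

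Let $\Cyc(U)\subset\V(U)$ be spanned by the $\alpha\gamma$ with $\gamma$ a cycle. It is a subcomplex of $\V_1(U)/\V_0(U)$. The undecorated cycle $L_k$ vanishes for even $k$, since rotation acts on it by $-1$. So contraction is zero on the span of the $L_k$, and restricting germs to the diagonal is a chain map
\[
\Cyc(U)\longrightarrow\bigoplus_{k\geq3}\Omega_c(U)\otimes\Q L_k.
\]
Filtering by $k$ shows that it is a quasi-isomorphism. Fix $k\geq3$ with $L_k\neq0$. For $\alpha\in H^{k-1}_c(U)$, let $\xi$ be a cocycle of $\Cyc(U)$ representing $\alpha\otimes L_k$. Then $\delta\xi$ is a cocycle of degree $0$ in $\V_0(U)$, and we define
\[
\kappa_U\colon H_c^{k-1}(U)\to\Q,\qquad\kappa_U(\alpha)=z_0[\delta\xi].
\]
By construction, these maps are compatible with extension by zero along open inclusions.

\begin{lemma}\label{lem:intrinsic}
The map $\kappa_U$ does not depend on $\tau$. It does not change when the orientation of $U$ is reversed.
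\end{lemma}

\begin{proof}
Two choices of $\tau$ differ on $U\times U$ by $d\eta$, with $\eta$ symmetric and supported on the diagonal. Because of this support condition, \eqref{eq:subst} is well defined on germs. It gives an isomorphism between the two versions of $\V(U)$ which preserves $\V_0(U)$ and fixes single vertices, and hence respects $z_0$. It changes $\xi$ by an element of $\V_0(U)$, which does not affect $[\delta\xi]$.

Reversing the orientation changes the signs of $\tau$ and $\int$. The substitution $s_{ij}\mapsto-s_{ij}$, $o_i\mapsto-o_i$ is an isomorphism between the two versions of $\V(U)$, and it respects $z_0$. It fixes $\Cyc(U)$ pointwise, since a cycle has as many edges as vertices.
\end{proof}

\begin{lemma}\label{lem:surgery}
For every closed oriented topological manifold $M$ of dimension $D\geq3$ we have $\kappa_M=0$.
\end{lemma}

\begin{proof}
Let $\alpha\in H^{k-1}(M)$, and pull it back to $Y=M\times[0,1]$. Every compact topological manifold of dimension at least $5$ has a handle decomposition, see \cite[Essay III]{KS} and \cite[Section 9.1]{FQ}. If $D=3$, then $Y$ is smoothable and has one as well. So we can write $\emptyset=Y_0\subset\dots\subset Y_r=Y$, where $Y_{i+1}$ is obtained from $Y_i$ by attaching a handle $T_i$. Put $N_i=\partial Y_i$.

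The oriented manifold $U=N_i\setminus T_i=N_{i+1}\setminus T_i$ is open in both $N_i$ and $N_{i+1}$. As $T_i$ is contractible and $k-1>0$, the class $\alpha$ lifts to $H^{k-1}(Y,T_i)$. Restrict a lift to
\[
\beta\in H^{k-1}(U\cup T_i,T_i)=H^{k-1}_c(U).
\]
The extensions of $\beta$ by zero are $\alpha|_{N_i}$ and $\alpha|_{N_{i+1}}$. By Lemma~\ref{lem:intrinsic},
\[
\kappa_{N_i}(\alpha|_{N_i})=\kappa_U(\beta)=\kappa_{N_{i+1}}(\alpha|_{N_{i+1}}).
\]
Since $N_0=\emptyset$ and $N_r=M\sqcup(-M)$, we get $0=\kappa_M(\alpha)+\kappa_{-M}(\alpha)=2\kappa_M(\alpha)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:z}]
Consider the maps
\[
\Cyc(M)\longrightarrow\V_1/\V_0\xleftarrow{\ f\ }B_0W_1\xrightarrow{\ z_0\ }(W_1,\partial')
\]
of complexes filtered by the number of edges. The middle map is a filtered quasi-isomorphism, and hence a filtered homotopy equivalence since we work over a field. On first pages, the resulting map $\Cyc(M)\to W_1$ is the inclusion of the leafless summand of $H^\bullet(M)\otimes C_{1,\bullet}(\Q)$. So it is a quasi-isomorphism by Lemma~\ref{lem:vacuum}(1).

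By naturality of connecting homomorphisms, it identifies $\kappa_1$ with the composite
\[
H^{-1}(\Cyc(M))\to H^0(\V_0)\xrightarrow{z_0}\Q.
\]
The components of this composite are the maps $\kappa_M$ for the various $k$. They vanish by Lemma~\ref{lem:surgery}. Thus $z$ extends over $W_1$, and then over all $W_g$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Factor the map $\Tw_R(\emptyset)\to\V$ of \eqref{eq:toloc} as a cofibration $\Tw_R(\emptyset)\to\tilde\V$ followed by a quasi-isomorphism. As $\tilde\V$ is cofibrant, $z$ is represented by a dgca map $\tilde\V\to\Q$. Its restriction $Z$ to $\Tw_R(\emptyset)$ is a partition function. Factor $\tilde\V\to\Q$ as a cofibration $\tilde\V\to P$ followed by a quasi-isomorphism. We obtain maps of collections
\begin{equation}\label{eq:zigzag}
\Graphs_R^Z(S)\leftarrow\Tw_R(S)\otimes_{\Tw_R(\emptyset)}P\to\Loc(S)\otimes_{\tilde\V}P\leftarrow\Omega(\Conf_S).
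\end{equation}
The left map is a quasi-isomorphism because $\Tw_R(S)$ is semi-free.

\begin{lemma}
The right map in \eqref{eq:zigzag} is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Filter $\Loc(S)$ by the weight $(g,e)$ of the union of the components that meet $S$. This is a filtration by dg $\V$-submodules. If a component of $\gamma$ contains two external vertices, then $M_\gamma=\emptyset$. Otherwise $M_\gamma$ is the product of $\Conf_S$ with one copy of $M$ for each component not meeting $S$. By the K\"unneth formula, multiplication therefore gives a quasi-isomorphism of $\V$-modules
\[
\Omega(\Conf_S)\otimes\bigotimes_{j\in S}G_\Q(\{j\})\otimes\V\longrightarrow\gr\Loc(S),
\]
where the middle factor has zero differential.

Now apply $-\otimes_{\tilde\V}P$, and note that $\V\otimes_{\tilde\V}P\simeq\Q$. For fixed $g$, the spectral sequence of the filtration by $e$ has as its first page the loop order $g$ part of
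\[
H^\bullet(\Conf_S)\otimes\bigotimes_{j\in S}G_\Q(\{j\}).
\]
The differential on this page contracts edges and cuts off leaves, which are evaluated by $z$. It is $-\id\otimes b$ by \eqref{eq:leaf}. By Lemma~\ref{lem:rooted}, only $H^\bullet(\Conf_S)$ in weight $(0,0)$ survives.
\end{proof}

\begin{lemma}\label{lem:gysin}
For $X(S)=\Omega(\Conf_S)$, the map $X^+(S)\to X(S\sqcup\{0\})$ given by $\sigma$ and $s_{0j}\mapsto h_{0j}$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The complement of $\Conf_{S\sqcup\{0\}}$ in $E=\Conf_S\times M$ is the disjoint union $Y$ of the sets $Y_j=\{x_0=x_j\}$. By flabbiness, the cone of the inclusion $\Omega_Y(E)\to\Omega(E)$ of the sections supported in $Y$ maps quasi-isomorphically to $\Omega(E\setminus Y)$. Our map factors through this cone by $s_{0j}\mapsto(\tau_{0j},h_{0j})$.

On the subcomplex $\Omega(\Conf_S)\otimes R$ this is the K\"unneth quasi-isomorphism to $\Omega(E)$. On quotients it is multiplication by the $\tau_{0j}$, with values in $\Omega_Y(E)=\bigoplus_j\Omega_{Y_j}(E)$. This is the Thom isomorphism, since $(E,E\setminus Y_j)$ is a bundle over $\Conf_S$ with fiber $(M,M\setminus\mathrm{pt})$.
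\end{proof}

Each of the four collections $X$ in \eqref{eq:zigzag} has a map $X^+(S)\to X(S\sqcup\{0\})$. It sends $s_{0j}$ to the edge for the first two, and to $h_{0j}$ for the last two. These maps commute with \eqref{eq:zigzag}. They are quasi-isomorphisms for the outer collections, by Proposition~\ref{prop:add} and Lemma~\ref{lem:gysin}, and hence for the inner ones.

The middle map of \eqref{eq:zigzag} is a quasi-isomorphism for $S=\emptyset$, where both sides have cohomology $\Q$. By induction on $|S|$ it is one for all $S$. Together with the quasi-isomorphism $A_{PL}\to\Omega$, this proves Theorem~\ref{thm:main}.\qed

\section{The Lambrechts--Stanley model}\label{sec:LS}

A \emph{Poincar\'e duality model} of $M$ is a finite dimensional non-negatively graded dgca $A\simeq A_{PL}(M)$ with $A^0=\Q$, together with a chain map $\epsilon\colon A\to\Q[-D]$ such that the pairing $\epsilon(aa')$ is non-degenerate. Such a model exists whenever $H^1(M;\Q)=0$ \cite[Theorem 1.1]{LS2}. There is a unique $\Delta_A\in (A\otimes A)^D$ satisfying \eqref{eq:diag} with $\epsilon$ in place of $\int$, and it is a symmetric cocycle.

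The dgca $F(A,S)$ of \cite{LS3} is generated over $A^{\otimes S}$ by elements $\omega_{ij}=(-1)^D\omega_{ji}$ of degree $D-1$, with $d\omega_{ij}=(\Delta_A)_{ij}$ and relations
\[
\omega_{ij}^2=0,\qquad\omega_{ij}\omega_{jl}+\omega_{jl}\omega_{li}+\omega_{li}\omega_{ij}=0,\qquad(a_i-a_j)\omega_{ij}=0.
\]
Rescaling $\epsilon$ only rescales the $\omega_{ij}$, so we may assume that $\epsilon$ induces $\int$.

Let $Z_\epsilon$ send $o\,a$ to $\epsilon(a)$ and every other connected graph to zero. It is a partition function on $\Tw_A(\emptyset)$: the only condition to check comes from graphs with a single edge, and it follows from \eqref{eq:leaf}. The next statement is due to Idrissi \cite{I1}, up to conventions.

\begin{prop}\label{prop:toF}
Killing all graphs with an internal vertex and sending $s_{ij}$ to $\omega_{ij}$ defines a quasi-isomorphism of collections $\Graphs_A^{Z_\epsilon}\to F(A,-)$.
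\end{prop}

\begin{proof}
The differential removes at most one internal vertex. So we must check that $\delta\Gamma$ maps to zero when $\Gamma$ has exactly one. If it is a leaf, this is \eqref{eq:leaf}. If it is bivalent, the two contractions cancel by the last relation. If it has a multiple edge, every contraction is zero or contains a square $\omega_{jl}^2$. In the remaining cases the last relation lets us factor out the decoration. The sum of the contractions is then the generalized Arnold relation, which holds in $H^\bullet(\Conf_S(\R^D))$ \cite[Chapter 8]{LV} and hence in $F(A,S)$.

For $X=F(A,-)$ the map $X^+(S)\to X(S\sqcup\{0\})$ is an isomorphism, by the standard monomial basis of $F(A,S)$ \cite{LS3}. The claim follows from Proposition~\ref{prop:add} by induction on $|S|$.
\end{proof}

\begin{prop}\label{prop:unique}
If $D\geq4$ and $H^1(M;\Q)=0$, then $\Graphs_A^Z\simeq\Graphs_A^{Z_\epsilon}$ as collections for every partition function $Z$.
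\end{prop}

\begin{proof}
All elements of $A^D$ are cocycles, so $Z=Z_\epsilon$ on single vertices. Next consider the functional $x\mapsto Z(o_1o_2s_{12}x)$ on $A\otimes A$. It is invariant under the flip, and it vanishes on coboundaries by \eqref{eq:leaf}. By Poincar\'e duality it equals $x\mapsto Z(o_1o_2\beta x)$ for a unique $\beta\in(A\otimes A)^{D-1}$, which is symmetric and closed. We compose $Z$ with the automorphism $s_{ij}\mapsto s_{ij}-\beta_{ij}$ of $\Tw_A$. After this, $Z=Z_\epsilon$ on all connected graphs with at most one edge.

The differential of a connected graph is at most quadratic in connected graphs. As in \cite[Section 7]{CW}, the shifted dual of the space of connected graphs is therefore a dg Lie algebra $\mathfrak g$. Its Maurer--Cartan elements are the dgca maps $\Tw_A(\emptyset)\to\Q$. Write $\mathfrak g=\prod_{w\geq1}\mathfrak g_w$, with $\mathfrak g_w$ dual to the graphs with $w-1$ edges. The bracket is additive in $w$, so $\mathfrak g$ is pro-nilpotent, and gauge equivalent Maurer--Cartan elements give homotopic maps.

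Twisting by $Z_\epsilon\in\mathfrak g_1$ gives a differential $d_A+\delta_1$, where $\delta_1$ raises $w$ by one. By \eqref{eq:leaf}, the transpose of $\delta_1$ acts on graphs with at least two edges as $-b$ plus the operation of cutting a non-separating edge. The latter lowers the loop order. Lemma~\ref{lem:vacuum}(3) thus shows that $(H(\mathfrak g,d_A),\delta_1)$ is exact in degree $1$ for $w\geq3$.

Let $Y_w$ be the lowest component of $Y=Z-Z_\epsilon$, so that $w\geq3$. The Maurer--Cartan equation gives $d_AY_w=0$ and $\delta_1Y_w+d_AY_{w+1}=0$. By exactness there are $X_{w-1}$ and $X_w$ of degree $0$ with
\[
d_AX_{w-1}=0,\qquad Y_w=\delta_1X_{w-1}+d_AX_w.
\]
The gauge transformation by $X=X_{w-1}+X_w$ subtracts $(d_A+\delta_1)X$ from $Y$, up to terms in $\mathfrak g_{\geq2w-1}$. So it moves $Y$ into $\mathfrak g_{\geq w+1}$. The product of the successive transformations converges, and $Z$ is homotopic to $Z_\epsilon$.
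\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LS}]
Choose a cofibrant $R$ with quasi-isomorphisms $\rho\colon R\to A$ and $\sigma\colon R\to A_{PL}(M)$, with $\rho$ surjective. Lift $\Delta_A$ to a symmetric cocycle $\Delta\in R\otimes R$, and let $Z$ be given by Theorem~\ref{thm:main}. Filtering by edges shows that $\rho$ induces a quasi-isomorphism $\Tw_R\to\Tw_A$. Since $\Tw_R(\emptyset)$ and $\Tw_A(\emptyset)$ are cofibrant, $Z$ is homotopic to $Z'\rho$ for a partition function $Z'$ on $\Tw_A(\emptyset)$. Propositions~\ref{prop:unique} and~\ref{prop:toF} now give
\[
A_{PL}(\Conf_\bullet(M))\simeq\Graphs_R^Z\simeq\Graphs_A^{Z'}\simeq\Graphs_A^{Z_\epsilon}\simeq F(A,-).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
The two manifolds have the same dimension $D$. If $D\geq4$, apply Theorem~\ref{thm:LS} to a common Poincar\'e duality model. If $D\leq2$, they are homeomorphic.

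If $D=3$, we compare $M$ with $S^3$. The complement $K$ of an open ball in $M$ is rationally acyclic, and $M/K=S^3$. Let $U\subset\Conf_n(M)$ be the open set of configurations with at most one point in $K$. The map $U\to\Conf_n(S^3)$ is proper with rationally acyclic fibers, so it is a rational cohomology isomorphism by the Vietoris--Begle theorem. The complement of $U$ is stratified by copies of $\Conf_r(K)\times\Conf_{n-r}(\R^3)$ with $r\geq2$. We have $H_c^\bullet(\Conf_r(K))=0$, because $K^r$ and all intersections of its diagonals are rationally acyclic. So $U\to\Conf_n(M)$ is an isomorphism on $H_c^\bullet$, and by Poincar\'e duality on rational homology.

Finally, if $M$ is simply connected and $D\geq3$, then $\Conf_n(M)$ is simply connected of finite type. Its rational homotopy type is then determined by $A_{PL}(\Conf_n(M))$.
\end{proof}

\section{The case of non-vanishing first Betti number}\label{sec:counter}

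The one-loop part of the partition function is closely related to Reidemeister torsion, see \cite{NW,Na}. This suggests testing invariance on mapping tori. We do so by a direct computation with real coefficients and smooth forms $\mathcal A$.

Let $m=D-1\geq2$. Let $N$ be a closed connected oriented smooth $m$-manifold. Let $\psi$ be an orientation-preserving diffeomorphism of $N$ such that $\psi^*$ has no eigenvalue $1$ on $H^i(N)$ for $0<i<m$. Put
\[
M=N\times[0,1]/(p,0)\sim(\psi(p),1),
\]
and call the second coordinate $t$. By the Wang sequence, $M$ has the rational cohomology ring of $S^1\times S^m$. Choose cocycles for the two generators and, if $m$ is even, a primitive for the square of the second. This defines a quasi-isomorphism from the minimal model of $S^1\times S^m$ to $A_{PL}(M)$.

\subsection{An invariant of the real homotopy type}
The forms $dt_1,dt_2$ give a basis of $H^1(\Conf_2(M))$. Therefore the graded algebra
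\[
\cR=H\bigl(\mathcal A(\Conf_2(M))[z_1,z_2]\bigr),\qquad dz_i=dt_i,
\]
together with the span of the derivations $\partial_i=\partial/\partial z_i$, depends only on the quasi-isomorphism type of $\mathcal A(\Conf_2(M))$.

On $M\times M$ the same construction gives $H^\bullet(S^m\times S^m)$, with $\partial_1=\partial_2=0$. On the diagonal it gives $H^\bullet(S^m)[z]$, where $z=z_1-z_2$ and $\partial_1=-\partial_2=d/dz$. A map from the second module to the first that commutes with $\partial_1$ is zero, since $d/dz$ is surjective. This applies to the Gysin map, so there is an exact sequence
\begin{equation}\label{eq:res}
0\to H^\bullet(S^m\times S^m)\to\cR\xrightarrow{\mathrm{res}}H^{\bullet-m}(S^m)[z]\to0.
\end{equation}
It also shows that $\partial_1+\partial_2=0$ on $\cR$. Hence the pair $(\cR,\partial_1)$ is an invariant, up to rescaling $\partial_1$.

\subsection{Computing the product}
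Consider the map
\[
N\times[0,1]\times N\to M\times M,\qquad(p,t,q)\mapsto([p,t],[q,\tfrac12]).
\]
It is transverse to the diagonal, whose preimage is $\{(p,\frac12,p)\}$. Pull back forms along it and substitute $z_1=y+t-1$ and $z_2=0$, where $y$ is a formal variable with $dy=0$. Restriction to $t=1$ gives an algebra map
\[
r\colon\cR\to H^\bullet(N\times N)[y]
\]
which takes $\partial_1$ to $d/dy$. Restriction to $t=0$ gives $\Psi Tr$, where $\Psi=\psi^*\otimes1$ and $T=e^{-d/dy}$ is the shift $y\mapsto y-1$. The two restrictions differ by the Gysin image of the residue:
\begin{equation}\label{eq:jump}
(1-\Psi T)\,r(\xi)=\pm\Delta_N\cdot\mathrm{res}(\xi)(y-\tfrac12).
\end{equation}
Here $\Delta_N$ is the diagonal class of $N$, and $H^\bullet(S^m)=H^0(N)\oplus H^m(N)$.

By \eqref{eq:res} and \eqref{eq:jump}, the map $r$ is injective and identifies $\cR^{2m}$ with $H^{2m}(N\times N)[y]\cong\R[y]$. It identifies $\partial_1\cR^m=(1-e^{-\partial_1})\cR^m$ with the set of elements
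\[
\xi_f=\frac{1-T}{1-\Psi T}\,f\Delta_N,\qquad f\in\R[y].
\]
The fraction means the identity on $H^0\otimes H^m$ and $H^m\otimes H^0$. On the other K\"unneth components $1-\Psi T$ is invertible, by our assumption on $\psi$. Thus $f\mapsto\xi_f$ is an isomorphism $\R[y]\cong\partial_1\cR^m$ commuting with $d/dy$.

Up to a fixed sign, $\int\Psi^p\Delta_N\cdot\Psi^q\Delta_N$ is the Lefschetz number of $\psi^{p-q}$. It follows that
\[
\xi_f\,\xi_{f'}=\pm\Theta_\psi\Bigl(\frac{\partial}{\partial y},\frac{\partial}{\partial y'}\Bigr)f(y)f'(y')\Big|_{y'=y}
\]
for all $f,f'\in\R[y]$, where $\Theta_\psi\in\R[[u,v]]$ is the power series
\[
\Theta_\psi(u,v)=\sum_{i=0}^m(-1)^i\operatorname{tr}\left(\frac{(1-e^{-u})(1-e^{-v})}{(1-\psi^*e^{-u})(1-(\psi^*)^{-1}e^{-v})}\,\Big|\,H^i(N)\right).
\]
This bilinear map determines $\Theta_\psi$. The automorphisms of $\R[y]$ that commute with $d/dy$ are the invertible power series in $d/dy$. We have thus shown the following.

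\begin{prop}\label{prop:theta}
The quasi-isomorphism type of $\mathcal A(\Conf_2(M))$ determines $\Theta_\psi$ up to a common rescaling of $u$ and $v$ and multiplication by $a(u)a(v)c(u+v)$, where $a$ and $c$ are invertible power series.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The manifold $S^1\times S^m$ corresponds to $N=S^m$ and $\psi=\id$, for which $\Theta=1+(-1)^m$.

For $m$ even, take $N=S^1\times S^{m-1}$ and let $\psi$ be a reflection on each factor. Then
\[
\Theta_\psi=2-2\tanh\frac u2\tanh\frac v2=\frac{2\cosh\frac{u-v}2}{\cosh\frac u2\cosh\frac v2}.
\]
The operator $\partial_u\partial_v(\partial_u-\partial_v)$ annihilates the logarithm of any product $a(u)a(v)c(u+v)$. It does not annihilate $\log\cosh\frac{u-v}2$. So $\Theta_\psi$ is not equivalent to a constant in the sense of Proposition~\ref{prop:theta}.

For $m$ odd, let $\Sigma$ be a torus minus an open disk. Take $N=\partial(\Sigma\times[-1,1]^{m-1})$, which is the connected sum of two copies of $S^1\times S^{m-1}$. Let $\psi$ be induced by a reflection of the cube and a diffeomorphism of $\Sigma$ acting on $H^1$ by $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Both reverse the orientation, so $\psi$ preserves it. With $\lambda=(1+\sqrt5)/2$, the eigenvalues of $\psi^*$ are $\lambda,-\lambda^{-1}$ on $H^1(N)$ and $\lambda^{-1},-\lambda$ on $H^{m-1}(N)$. These four numbers are distinct. So $\Theta_\psi$, viewed as a rational function of $e^{-u}$ and $e^{-v}$, has a pole along $e^{-u}=\lambda^{-1}$. In particular $\Theta_\psi\neq0$, whereas $\Theta=0$ for $S^1\times S^m$.
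\end{proof}

\end{document}
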